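\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem*{mainp}{Main Problem}
\theoremstyle{definition}
\newtheorem{pb}{Problem}[section]

\newcommand{\bn}{\mathbb N}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\be}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Asymptotic convexity and the minimality of Hilbert space]{Asymptotic uniform convexity and the minimality of Hilbert space}
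\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive Banach space $Z$ that is asymptotically uniformly convex and asymptotically uniformly smooth, and into which no infinite dimensional Banach space of finite cotype coarsely embeds. In particular $Z$ does not coarsely contain Hilbert space, although its block sequences satisfy the Hilbertian estimates up to an arbitrarily slowly growing factor. No space with a $c_0$ spreading model coarsely embeds into $Z$ either. Hence there is no coarse dichotomy between Hilbert space and spaces with the asymptotic behavior of Tsirelson's original space. The proof rests on a new concentration inequality for maps on the Hilbert ball. We also show that Hilbert space is minimal in a different, linear sense: for every infinite dimensional Banach space $X$, it is isometric to a quotient of a subspace of $X\oplus_2X^*$.
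\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
By Dvoretzky's theorem, the finite dimensional Euclidean spaces are found in every infinite dimensional Banach space. It was hoped for some time that $\ell_2$ itself could be found there, if only through a coarse embedding. Nowak \cite{Nowak} obtained such an embedding into $\ell_p$. Ostrovskii \cite{Ostrovskii}, using the generalized Mazur maps of Odell and Schlumprecht \cite{OS1}, obtained one into every space with an unconditional basis and finite cotype. Baudier, Lancien and Schlumprecht \cite{BLS} then showed that $\ell_2$ does not coarsely embed into Tsirelson's original space $T^*$.

Their obstruction comes from the resemblance between $T^*$ and $c_0$ at infinity, which forces Lipschitz maps on the infinite Hamming graphs to concentrate. With Motakis they proved that this concentration characterizes the reflexive asymptotic-$c_0$ spaces, found a quasi-reflexive space that omits the Hamming graphs \cite{BLMS1}, and studied a weaker form of the obstruction \cite{BLMS2}. We refer to \cite{Book} for a general account. The Hamming graphs can only be used in spaces with a $c_0$ spreading model, because they embed equi-coarsely into all other infinite dimensional spaces \cite{BLS}.

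The last problem of \cite{BLS} asks whether one spreading model different from $c_0$ is enough to embed $\ell_2$. Behind it lies a more structural question, in which $c_0$-like behavior is excluded everywhere in the space.

\begin{mainp}
Does every infinite dimensional Banach space coarsely contain either $\ell_2$ or a space with a $c_0$ spreading model? Does every infinite dimensional asymptotically uniformly convex space coarsely contain $\ell_2$?
\end{mainp}

The known coarse invariants give no reason to doubt this. Metric cotype \cite{MN} and Kalton's property $\mathcal Q$ \cite{Kalton} cannot exclude $\ell_2$, and the Hamming graphs embed into every subspace of infinite dimension of an asymptotically uniformly convex space. We show nevertheless that both answers are negative, even for spaces whose asymptotic structure is almost that of Hilbert space.

\subsection{Main results}
Notation is explained in Section \ref{S:2}. Our main result is the following rigidity theorem.

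\begin{thmA}
Let $g\colon\bn\to[1,\infty)$ be non-decreasing and unbounded. There is a reflexive Banach space $Z$ with a $1$-unconditional and $1$-spreading basis that has the following properties.
\begin{enumerate}
\item Every block sequence $z_1<\dots<z_n$ satisfies
\[
\frac1{32\,g(n)}\sum_{i=1}^n\|z_i\|^2\le\Big\|\sum_{i=1}^nz_i\Big\|^2\le\sum_{i=1}^n\|z_i\|^2 .
\]
\item For every $q>2$, $Z$ has an equivalent norm that is both asymptotically uniformly smooth with power type $2$ and asymptotically uniformly convex with power type $q$.
\item If a Banach space $X$ coarsely embeds into $Z$, or if $B_X$ uniformly embeds into $Z$, then every spreading model of $X$ contains the spaces $\ell_\infty^n$ uniformly, and no spreading model of $X$ is isomorphic to $c_0$.
\end{enumerate}
\end{thmA}

Assertion (1) cannot be improved, since for bounded $g$ it would make $Z$ isomorphic to $\ell_2$. Spreading models of $X$ are finitely representable in $X$, so (3) has the following consequence.

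\begin{corB}
No infinite dimensional Banach space of finite cotype coarsely embeds into $Z$. In particular, neither $\ell_2$ nor any $\ell_p$, $1\le p<\infty$, coarsely embeds into $Z$, and their unit balls do not uniformly embed into $Z$.
\end{corB}

This settles the Main Problem, and with it the last problem of \cite{BLS}. A space that coarsely embeds into $T^*$ has only $c_0$ spreading models \cite[Theorem A]{BLS}. A space that coarsely embeds into a space of non-trivial type has finite cotype \cite{MN}. Therefore $Z$ is coarsely unrelated to both $\ell_2$ and $T^*$.

\begin{corC}
An infinite dimensional Banach space that coarsely embeds into $Z$ coarsely embeds neither into $T^*$ nor into any Banach space of non-trivial type.
\end{corC}

The main ingredient of Theorem A is a concentration inequality, proved in Section \ref{S:5}.

\begin{thmD}
There is a universal constant $C$ with the following property. Let $f\colon B_{\ell_2}\to Z$ be bounded, and let $\delta,\omega>0$ be such that $\|f(u)-f(v)\|\le\omega$ whenever $\|u-v\|_2\le\delta$. Then there are disjointly supported unit vectors $u,v$ with
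\[
\|f(u)-f(v)\|\le C\omega .
\]
\end{thmD}

Let us describe the mechanism. To a vector of $Z$ we attach a \emph{profile}, whose $j$-th entry measures what is gained by cutting the vector into $n_j$ pieces. The norm of $Z$ is defined by taking the norm of this profile in $T^*$. Thus Tsirelson's space acts on the scales of a vector, and is invisible on block sequences. Hilbert space contains a Hamming family of vectors that are almost invariant under very fine translations. Concentration in $T^*$ shows that the profiles of their images are carried by a bounded range of scales. Translation invariance shows that such scales cannot carry the norm.

The space $Z$ is modeled on Schlumprecht's space \cite{Schlumprecht} and on the variant in \cite{OS2}, where the scales are combined by an $\ell_2$-norm. Our test vectors are akin to those used by Krivine \cite{Krivine} and by Kutzarova and Lin \cite{KL} in the linear theory.

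Theorem A shows that even very strong asymptotic hypotheses do not make Hilbert space minimal for coarse embeddings. Our last result says that an infinite dimensional form of Dvoretzky's theorem does hold in all Banach spaces, provided that one allows quotients and takes the dual into account.

\begin{thmE}
For every infinite dimensional Banach space $X$, the space $\ell_2$ is isometric to a quotient of a closed subspace of $X\oplus_2X^*$.
\end{thmE}

The dual cannot be omitted, as $X=\ell_p$ with $1<p<2$ shows. Theorem E may be seen as an infinite dimensional counterpart of Milman's quotient of subspace theorem \cite{Milman}. For $X=\ell_p$ an isomorphic version follows from the interpolation method of Lions and Peetre \cite{LP}. We have not found the general statement in the literature. Its proof, in Section \ref{S:7}, is independent of the rest of the article.

\section{Preliminaries}\label{S:2}

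All Banach spaces are real. For a vector $z$ in a space with a basis and $A\subset\bn$, we write $Az$ for the restriction of $z$ to $A$. We write $z<z'$ if $\max\supp z<\min\supp z'$, and $n\le z$ if $n\le\min\supp z$. A basis is $1$-spreading if it is isometrically equivalent to its subsequences.

\subsection{Nonlinear embeddings and asymptotic moduli}
For a map $\psi$ between metric spaces, $\rho_\psi(t)$ is the infimum of $d(\psi(x),\psi(y))$ over $d(x,y)\ge t$, and $\omega_\psi(t)$ is its supremum over $d(x,y)\le t$. The map is a \emph{coarse embedding} if $\omega_\psi$ is finite and $\rho_\psi(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\omega_\psi(t)\to0$ as $t\to0$ and $\rho_\psi(t)>0$ for $t>0$. In both cases the image of a ball of a Banach space is bounded.

With $Y$ ranging over the closed subspaces of finite codimension of $X$, put
\[
\bar\delta(t)=\inf_{x\in S_X}\sup_Y\inf_{y\in S_Y}\|x+ty\|-1,\qquad
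\bar\rho(t)=\sup_{x\in S_X}\inf_Y\sup_{y\in S_Y}\|x+ty\|-1 .
\]
The norm is \emph{asymptotically uniformly convex with power type $q$} if $\bar\delta(t)\ge ct^q$ on $(0,1]$ for some $c>0$. It is \emph{asymptotically uniformly smooth with power type $2$} if $\bar\rho(t)\le c't^2$ there for some $c'$.

\subsection{Spreading models}\label{S:2.2}
A finite set $S\subset\bn$ is \emph{admissible} if it is empty or $|S|\le\min S$. We use the following standard facts \cite{BeL}. Every infinite dimensional Banach space $X$ has a spreading model. If $E$ is a spreading model of $X$ with fundamental sequence $(e_i)$, then there is a sequence $(x_i)$ in $X$ such that
\begin{equation}\label{E:sm}
\frac12\Big\|\sum a_ie_i\Big\|_E\le\Big\|\sum a_ix_i\Big\|_X\le2\Big\|\sum a_ie_i\Big\|_E
\quad\text{if $\supp(a_i)$ is admissible.}
\end{equation}
The sequence $(e_{2i-1}-e_{2i})$ is unconditional, and is again the fundamental sequence of a spreading model of $X$. If $X$ has a spreading model isomorphic to $c_0$, it has one with $\frac12\max|a_i|\le\|\sum a_ie_i\|\le2\max|a_i|$.

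We also need the theorem of Odell and Schlumprecht \cite[Theorem 2.1]{OS1}, composed with the Mazur map (see also \cite[Chapter 9]{BL}). The preservation of supports is part of their construction.

\begin{thm}\label{T:OS}
Let $E$ have an unconditional basis and not contain the spaces $\ell_\infty^n$ uniformly. Then there is a uniform homeomorphism $\Theta\colon S_{\ell_2}\to S_E$ that preserves supports.
\end{thm}

The positively homogeneous extension of $\Theta$ is uniformly continuous on $B_{\ell_2}$.

\subsection{Tsirelson's space}
We denote by $\|\cdot\|_*$ the norm of $T^*$ and by $(e_j^*)$ its normalized $1$-unconditional basis \cite{Tsirelson,CS}. The space $T^*$ is reflexive. Its unit ball is the closed convex hull of the smallest set $\mathcal K$ that contains every $\pm e_j^*$ and contains $\frac12(w_1+\dots+w_n)$ whenever $w_i\in\mathcal K$ and $n\le w_1<\dots<w_n$. One has
\begin{equation}\label{E:T1}
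\Big\|\sum_{i=1}^nw_i\Big\|_*\le2\max_i\|w_i\|_*\quad\text{whenever }n\le w_1<\dots<w_n .
\end{equation}
The basis is equivalent to its shift (see \cite{CJT} or \cite[Chapter I]{CS}), so there is $D\ge1$ with
\begin{equation}\label{E:T2}
\Big\|\sum_jc_{j+1}e_j^*\Big\|_*\le D\Big\|\sum_jc_je_j^*\Big\|_* .
\end{equation}
Let $Q_J$ be the projection of $T^*$ onto the coordinates $j>J$. The next lemma says that, in an upper estimate, the tail of a vector only matters through its norm.

\begin{lem}\label{L:dom}
If $v,w\in T^*$ have non-negative coordinates and $J\in\bn$, then
\[
\|v\|_*\le\|w\|_*+\sum_{j\le J}(v_j-w_j)^++\Big(\|Q_Jv\|_*-\frac12\|Q_Jw\|_*\Big)^+ .
\]
\end{lem}

\begin{proof}
Write $w^\circ=w-Q_Jw$. Let $\mathcal C$ be the set of $w\in B_{T^*}$ such that $w^\circ+\frac12\|Q_Jw\|_*z\in B_{T^*}$ for all $z\in B_{T^*}$ supported in $(J,\infty)$. This set is closed, and it is convex by unconditionality. We show by induction that $\mathcal K\subset\mathcal C$.

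If $w^\circ=0$ or $Q_Jw=0$ there is nothing to prove. Otherwise $w=\frac12(w_1+\dots+w_n)$ as above. Let $i$ be the last index with $w_i^\circ\ne0$. If $i<n$, then
\[
w^\circ+\tfrac12z=\tfrac12(w_1+\dots+w_{i-1}+w_i^\circ+z)\in B_{T^*}
\]
by \eqref{E:T1}, which suffices since $\|Q_Jw\|_*\le1$. If $i=n$, then
\[
w^\circ+\tfrac12\|Q_Jw\|_*z=\tfrac12\Big(w_1+\dots+w_{n-1}+\big(w_n^\circ+\tfrac12\|Q_Jw_n\|_*z\big)\Big),
\]
and we conclude by the induction hypothesis and \eqref{E:T1}.

Hence $\mathcal C=B_{T^*}$. By homogeneity, $\|w^\circ+z\|_*\le\|w\|_*$ whenever $z=Q_Jz$ and $\|z\|_*\le\frac12\|Q_Jw\|_*$. Take for $z$ the largest multiple $\lambda Q_Jv$, $0\le\lambda\le1$, that satisfies this condition. Then $0\le v\le w^\circ+z+(v^\circ-w^\circ)^++(1-\lambda)Q_Jv$, and the lemma follows.
\end{proof}

\section{The space $Z$}\label{S:3}

Fix powers of two $2\le n_1<n_2<\cdots$ with $n_{j+1}\ge n_j^2$ and $g(n_j)\ge2^{j+1}$. Put $\theta_j=2^{-j-4}$, so that
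\[
\theta_j=2\theta_{j+1},\qquad\sum_j\theta_j=\frac1{16},\qquad n_j\ge2^{2^{j-1}} .
\]
For $x\in c_{00}$ let $|x|_0=\|x\|_\infty$ and
\[
|x|_{m+1}=\max\Big\{\|x\|_\infty,\ \Big\|\sum_j\theta_j\Big(\max\sum_{i\le n_j}|A_ix|_m\Big)e_j^*\Big\|_*\Big\},
\]
where the inner maximum is over pairwise disjoint, possibly empty, intervals $A_i$ of $\bn$. These norms increase with $m$ and are bounded by the $\ell_1$-norm. Their limit $|\cdot|_\infty$ is $1$-unconditional and $1$-spreading. We let $Z$ be the completion of $c_{00}$ for the $2$-convexified norm $\|z\|=|(z_i^2)_i|_\infty^{1/2}$.

Define, again with disjoint intervals $A_i$,
\[
\Sigma_j(z)=\sup\sum_{i\le n_j}\|A_iz\|^2,\qquad\Phi(z)=\sum_j\theta_j\Sigma_j(z)e_j^* .
\]
We call $\Phi(z)$ the \emph{profile} of $z$. By construction,
\begin{equation}\label{E:Z1}
\|z\|^2=\max\big\{\|z\|_\infty^2,\ \|\Phi(z)\|_*\big\},\qquad\text{and hence}\quad\Sigma_j(z)\le\|z\|^2/\theta_j .
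\end{equation}
This holds first on $c_{00}$, and then on $Z$ by continuity. Each $\Sigma_j$ is the square of an equivalent $1$-unconditional norm. So it is convex, and coordinatewise
\begin{equation}\label{E:Z2}
\Phi(z+z')\le2\Phi(z)+2\Phi(z').
\end{equation}
The triangle inequality for $|\cdot|_\infty$ gives, for disjointly supported $z$ and $z'$,
\begin{equation}\label{E:Z3}
\|z+z'\|^2\le\|z\|^2+\|z'\|^2,\qquad\Sigma_j(z+z')\le\Sigma_j(z)+\Sigma_j(z').
\end{equation}
Finally, if $z=z_1+\dots+z_m$ with $z_1<\dots<z_m$ and $m\le n_j$, then
\begin{equation}\label{E:Z4}
\sum_i\|z_i\|^2\le\Sigma_j(z),\qquad\sum_i\Sigma_j(z_i)\le\Sigma_{j+1}(z).
\end{equation}
The second inequality holds because $n_j^2\le n_{j+1}$.

\begin{prop}\label{P:linear}
The space $Z$ is reflexive and satisfies assertions $(1)$ and $(2)$ of Theorem A.
\end{prop}

\begin{proof}
The upper estimate in (1) is \eqref{E:Z3}. If $j$ is the least index with $n\le n_j$, then \eqref{E:Z1} and \eqref{E:Z4} give $\sum_{i\le n}\|z_i\|^2\le2^{j+4}\|\sum_{i\le n}z_i\|^2$. Our choice of $(n_j)$ ensures that $2^{j+4}\le32g(n)$, which proves (1). It also ensures that $2^{j+4}\le64\log_2(2n)$.

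Consequently, for disjoint intervals $A_i$, the $n$-th largest of the numbers $\|A_iz\|$ is at most $8\|z\|(\log_2(2n)/n)^{1/2}$. So for $q>2$ the formula
\[
\|z\|_{(q)}=\sup\Big(\sum_i\|A_iz\|^q\Big)^{1/q},
\]
with the supremum over all families of disjoint intervals, defines an equivalent norm. For $z<z'$ we have
\[
\big(\|z\|_{(q)}^q+\|z'\|_{(q)}^q\big)^{1/q}\le\|z+z'\|_{(q)}\le\big(\|z\|_{(q)}^2+\|z'\|_{(q)}^2\big)^{1/2},
\]
the right inequality by \eqref{E:Z3} and Minkowski's inequality in $\ell_{q/2}$. Hence $\bar\delta(t)\ge(1+t^q)^{1/q}-1$ and $\bar\rho(t)\le(1+t^2)^{1/2}-1$ for this norm. The same two estimates show that the basis is boundedly complete and shrinking, so $Z$ is reflexive.
\end{proof}

\section{Iterated limits}\label{S:4}

We shall decompose nonlinear maps into blocks by taking iterated weak limits, as in \cite{Kalton,BLS}. It is convenient to index the variables by real numbers, so that they can be translated.

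Fix a free ultrafilter $\cU$ on $\bn$. A \emph{cylinder function} is a bounded function $F$ of $s\in\bn^{\br}$ that depends only on the coordinates $s(t)$ with $t$ in a finite set $S=\{t_1<\dots<t_m\}$. If $F$ is real valued, put
\[
\lim_sF(s)=\lim_{s(t_1),\,\cU}\cdots\lim_{s(t_m),\,\cU}F(s).
\]
This does not change if $S$ is enlarged, or if the coordinates are relabeled by an increasing bijection of $\br$. It is the limit along an ultrafilter on $\bn^S$, and ``almost all $s$'' refers to that ultrafilter. Almost all $s$ are increasing on $S$, with $s(S)$ admissible.

Let $F$ take values in $Z$ or in $T^*$. We write $\|F\|$, respectively $\|F\|_*$, for the limit of the norm of $F(s)$. Let $\be_tF$ be the iterated weak limit of $F$ in the coordinates $>t$, and $\be_{t-}F$ its iterated weak limit in the coordinates $\ge t$. Let $\be F$ be the vector obtained by taking the weak limit in all coordinates. For $I\subset\br$ put
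\[
\partial_tF=\be_tF-\be_{t-}F,\qquad P_IF=\sum_{t\in I}\partial_tF,\qquad\text{so that}\quad F=\be F+P_\br F .
\]
If $F$ does not depend on $s(t)$, then $\partial_tF=0$ and $P_IF$ does not depend on $s(t)$. The translate $F^h(s)=F(s(\cdot+h))$ satisfies
\begin{equation}\label{E:transl}
\be F^h=\be F,\qquad P_I(F^h)=(P_{I-h}F)^h .
\end{equation}
For $Z$-valued $F$ we also set
\[
\sigma_j(F)=\lim_s\Sigma_j(F(s)),\qquad\phi(F)=\be\,\Phi(F)=\sum_j\theta_j\sigma_j(F)e_j^* .
\]
By weak lower semicontinuity, $\|\phi(F)\|_*\le\|\Phi(F)\|_*\le\|F\|^2$.

\begin{lem}\label{L:blocks}
Let finitely many cylinder functions depend only on the coordinates in $S$, and let $\vep>0$ and $J\in\bn$. For almost all $s$ there are finite intervals $[1,J]\subset A_0<A_{t_1}<\dots<A_{t_m}$ such that, for each of these functions $F$, the vectors $\be F$ and $\partial_tF(s)$, $t\in S$, are within $\vep$ of their restrictions to $A_0$ and $A_t$ respectively.
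\end{lem}

\begin{proof}
Choose $A_0=[1,p_0]$ long enough. Suppose that $p_{i-1}$ has been chosen as a function of $s(t_1),\dots,s(t_{i-1})$. The vector $\partial_{t_i}F(s)$ depends only on $s(t_1),\dots,s(t_i)$, and it tends weakly to $0$ as $s(t_i)$ runs along $\cU$. So its restriction to $[1,p_{i-1}]$ has norm less than $\vep/2$ for $s(t_i)$ in a member of $\cU$. Now choose $p_i$ so that its restriction to $(p_i,\infty)$ has norm less than $\vep/2$, and let $A_{t_i}=(p_{i-1},p_i]$.
\end{proof}

In the limit, therefore, the vectors $\be F$ and $\partial_tF$ behave like successive blocks.

\begin{lem}\label{L:rules}
Let $F$ be a $Z$-valued cylinder function.
\begin{enumerate}
\item[(a)] For $I\subset\br$ one has $\|P_IF\|\le\|F\|$. If $I\subset I_1\cup\dots\cup I_m$, then $\sigma_j(P_IF)\le\sum_i\sigma_j(P_{I_i}F)$.
\item[(b)] If $I_1,\dots,I_m$ are disjoint intervals contained in $I$ and $m\le n_j$, then
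\[
\sum_i\|P_{I_i}F\|^2\le\sigma_j(P_IF)\le\frac{\|F\|^2}{\theta_j},\qquad\sum_i\sigma_j(P_{I_i}F)\le\sigma_{j+1}(P_IF).
\]
\item[(c)] Let an interval $I$ be partitioned into finitely many intervals, called cells, and assume that $\|P_{I'}F\|^2\le\kappa$ for each cell $I'$. Then $\|P_IF\|^2\le\kappa+\|\Phi(P_IF)\|_*$. Moreover, for each $j$ there are at most $n_j$ disjoint intervals $I_i\subset I$, each a union of cells, with
\[
\sigma_j(P_IF)\le\sum_i\|P_{I_i}F\|^2+2n_j\kappa .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Assertions (a) and (b) follow from Lemma \ref{L:blocks}, unconditionality, \eqref{E:Z1}, \eqref{E:Z3} and \eqref{E:Z4}. For (c), let $z$ be a sum of successive blocks, one for each cell, all of squared norm at most $\kappa$. Then $\|z\|_\infty^2\le\kappa$. An interval of $\bn$ contains a run of consecutive blocks and cuts at most two others. By \eqref{E:Z3}, $\Sigma_j(z)$ is thus at most $2n_j\kappa$ plus the sum of the squared norms of at most $n_j$ disjoint runs. There are finitely many families of runs, so Lemma \ref{L:blocks} and \eqref{E:Z1} give (c).
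\end{proof}

The next lemma is a localized form of the concentration inequality of \cite{BLS}. It says that the part of a $T^*$-valued function that escapes to infinity can be detected by removing a single variable.

\begin{lem}\label{L:escape}
Let $G\ge0$ be a $T^*$-valued cylinder function, depending on the coordinates in a non-empty finite set $S$. There is $t\in S$ with the following property. If $G',H\ge0$ are $T^*$-valued cylinder functions, $G'$ does not depend on $s(t)$, and $G\le2G'+2H$ for almost all $s$, then
\[
\|G-\be G\|_*\le4\|Q_JH\|_*\qquad\text{for every }J .
\]
\end{lem}

\begin{proof}
Choose $t\in S$ for which $\|\partial_tG\|_*$ is largest. Apply Lemma \ref{L:blocks} to $G$ and $G'$, with $A_0$ containing $[1,J+|S|]$. By \eqref{E:T1} we get $\|G-\be G\|_*\le2\|\partial_tG\|_*$. Up to arbitrarily small errors, $A_tG(s)=\partial_tG(s)$ and $A_tG'(s)=\partial_tG'(s)=0$. Restricting the inequality $G\le2G'+2H$ to $A_t\subset(J,\infty)$ gives $\|\partial_tG\|_*\le2\|Q_JH\|_*$.
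\end{proof}

\section{The concentration inequality}\label{S:5}

For the application to spreading models we need a slightly stronger form of Theorem D. Let $\mathcal B$ be the set of vectors in $B_{\ell_2}$ with admissible support. Call a pair $u,v\in\mathcal B$ \emph{admissible} if $\supp u\cup\supp v$ is admissible.

\begin{thm}[Concentration inequality]\label{T:CI}
There is a universal constant $C$ with the following property. Let $f\colon\mathcal B\to Z$ be bounded, and let $\delta,\omega>0$ be such that $\|f(u)-f(v)\|\le\omega$ for all admissible pairs with $\|u-v\|_2\le\delta$. Then $\|f(u)-f(v)\|\le C\omega$ for some admissible pair of disjointly supported unit vectors.
\end{thm}

\begin{proof}
Let $b=\sup\|f\|^2$. For a finitely supported $u\colon\br\to\br$ with $\|u\|_2\le1$, define the cylinder function
\[
F[u](s)=f\Big(\sum_tu(t)e_{s(t)}\Big)
\]
when $s$ is increasing on $\supp u$ with admissible image, and $F[u](s)=0$ otherwise. Then $F[u(\cdot-h)]=F[u]^h$, and $\|F[u]-F[v]\|\le\omega$ if $\|u-v\|_2\le\delta$.

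\medskip\noindent{\bf Step 1. The test vectors.}
Fix an integer $R\ge2/\delta^2$ and put $k=R(R+2)^2$. For $a\in\bn$ let $\Gamma_a$ be the set of odd multiples of $1/(2n_a)$. These sets are pairwise disjoint, and $\Gamma_a$ is invariant under translation by $1/n_a$. For $\bar a=(a_1<\dots<a_k)$ put
\[
u_{\bar a}=\sum_{l=1}^kv_{a_l},\qquad\text{where}\quad v_a=(kRn_a)^{-1/2}\,\mathbf 1_{\Gamma_a\cap[0,R)} .
\]
Each $v_a$ has squared norm $1/k$, so $u_{\bar a}$ is a unit vector. Each of the following operations changes $u_{\bar a}$ by a vector of squared norm at most $2/R\le\delta^2$:
\begin{enumerate}
\item[(i)] translation by a multiple of $1/n_{a_1}$ lying in $[0,1]$;
\item[(ii)] deletion of at most $(R+2)^2$ of the summands $v_{a_l}$;
\item[(iii)] deletion of at most $n_{a_1}$ points of the support.
\end{enumerate}

\medskip\noindent{\bf Step 2. The choice of $\bar a$.}
Let $\cW$ be the set of non-empty intervals $[p,p')\subset[-1,R+1)$ with integer endpoints, so that $|\cW|\le(R+2)^2$. For $W\in\cW$, regard
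\[
G_W(\bar a)=\phi\big(P_WF[u_{\bar a}]\big)
\]
as a $T^*$-valued cylinder function of the $k$ variables $a_1,\dots,a_k$, extended by $0$ to non-increasing tuples. Lemma \ref{L:escape} provides an index $l(W)\in\{1,\dots,k\}$. Obtain $u'_{\bar a}$ from $u_{\bar a}$ by deleting all the summands with index $l(W)$, $W\in\cW$. Put
\[
H_W(\bar a)=\phi\big(P_W(F[u_{\bar a}]-F[u'_{\bar a}])\big).
\]
The function $\phi(P_WF[u'_{\bar a}])$ does not depend on $a_{l(W)}$. By \eqref{E:Z2} and Lemma \ref{L:escape},
\begin{equation}\label{E:labels}
\lim_{\bar a}\|G_W(\bar a)-\be G_W\|_*\le4\lim_{\bar a}\|Q_JH_W(\bar a)\|_*\qquad\text{for every }J .
\end{equation}

Let $\vep=\omega^2/((R+1)(8D+3))$. Choose $r_0$ so that
\begin{equation}\label{E:r0}
\|Q_{r_0}\be G_W\|_*\le\vep\quad(W\in\cW),\qquad\frac{2b}{\theta_{r+2}\,n_r^2}\le\vep\quad(r\ge r_0).
\end{equation}
Next choose $d\ge1$ with $4^{-d}b/\theta_{r_0}\le\vep$, and put $r_1=r_0+2d$ and $M=n_{r_1}$. Finally, using \eqref{E:labels}, fix $\bar a$ such that $n_{a_1}\ge(R+1)^2M^2$ and
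\[
\|G_W(\bar a)-\be G_W\|_*\le4\|Q_{r_1}H_W(\bar a)\|_*+\vep\qquad(W\in\cW).
\]
Note that $M$ divides $n_{a_1}$. From now on we write
\[
u=u_{\bar a},\qquad x=F[u],\qquad\Delta=F[u]-F[u'_{\bar a}].
\]
By (ii) we have $\|\Delta\|\le\omega$, and our choices give
\begin{equation}\label{E:tailW}
\|Q_r\phi(P_Wx)\|_*\le4\|Q_r\phi(P_W\Delta)\|_*+2\vep\qquad(W\in\cW,\ r_0\le r\le r_1).
\end{equation}

\medskip\noindent{\bf Step 3. Averaging over translations.}
Put
\[
y=\frac1M\sum_{i=0}^{M-1}x^{i/M}.
\]
By (i) we have $\|x-y\|\le\omega$. Also $\be y=\be x$, and $y$ depends only on coordinates in $[0,R+1)$.

For $r\le r_1$ let $\cG_r$ be the set of non-empty intervals $I=[\alpha,\beta)\subset[0,R+1)$ with $\alpha,\beta\in n_r^{-1}\bz$. These sets increase with $r$. For such an interval put $\ell(I)=\min\{1,\beta-\alpha\}$ and $W=W(I)=[\lfloor\alpha\rfloor-1,\lceil\beta\rceil)\in\cW$. We claim that for $I\in\cG_r$,
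\begin{align}
\|P_Iy\|^2&\le\ell(I)\,b/\theta_r,\label{E:cell}\\
\sigma_j(P_Iy)&\le\ell(I)\,\sigma_{j+1}(P_Wx)&&(j\ge r),\label{E:merge}\\
\ell(I)\,\sigma_j(P_W\Delta)&\le\frac1M\sum_{|i|\le3M}\sigma_j\big(P_I\Delta^{i/M}\big)&&(j\ge1).\label{E:cover}
\end{align}
Indeed, $m=M\ell(I)$ is a positive integer. Group the indices $i$ into the $m$ residue classes modulo $m$.

Within one class, the intervals $I-i/M$ with $0\le i<M$ are disjoint and contained in $W$. There are at most $\lceil1/\ell(I)\rceil\le n_r$ of them. By convexity and \eqref{E:transl},
\[
\|P_Iy\|^2\le\frac1M\sum_{i=0}^{M-1}\|P_{I-i/M}x\|^2,\qquad\sigma_j(P_Iy)\le\frac1M\sum_{i=0}^{M-1}\sigma_j(P_{I-i/M}x).
\]
Applying Lemma \ref{L:rules}(b) to each class gives \eqref{E:cell} and \eqref{E:merge}.

Within one class, the intervals $I-i/M$ with $|i|\le3M$ cover $(\alpha-2,\beta+2)$, which contains $W$. Applying Lemma \ref{L:rules}(a) to each class gives \eqref{E:cover}.

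\medskip\noindent{\bf Step 4. The large scales.}
For each $I\in\cG_{r_1}$, Lemma \ref{L:escape} applied to $\Phi(P_Iy)$ provides a point $t(I)$. Let $S$ be the set of these points. Then $|S|\le(R+1)^2M^2\le n_{a_1}$. Put
\[
y'=\frac1M\sum_{i=0}^{M-1}F\big[u(\cdot-i/M)\mathbf 1_{\br\setminus S}\big],\qquad\Lambda=y-y'.
\]
By (iii) we have $\|\Lambda\|\le\omega$. Since $P_Iy'$ does not depend on $s(t(I))$, \eqref{E:Z2} and Lemma \ref{L:escape} give
\begin{equation}\label{E:atoms}
\|\Phi(P_Iy)-\phi(P_Iy)\|_*\le4\|Q_J\Phi(P_I\Lambda)\|_*\qquad(I\in\cG_{r_1},\ J\in\bn).
\end{equation}
We now collect all the small increments that we have met:
\begin{align*}
\nu(I)&=\|P_I\Lambda\|^2+\frac1M\sum_{|i|\le3M}\|P_I\Delta^{i/M}\|^2,\\
\Psi_I&=\Phi(P_I\Lambda)+\frac1M\sum_{|i|\le3M}\Phi\big(P_I\Delta^{i/M}\big).
\end{align*}
By \eqref{E:Z1} and Lemma \ref{L:rules}(a),
\begin{equation}\label{E:nu}
\|\Psi_I\|_*\le\nu(I)\le8\omega^2 .
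\end{equation}
By Lemma \ref{L:rules}(b), any family of at most $n_j$ disjoint intervals $I_i\subset I$ satisfies
\begin{equation}\label{E:super}
\theta_j\sum_i\nu(I_i)\le(\be\Psi_I)_j .
\end{equation}

Let $r_0\le r\le r_1$, $I\in\cG_r$ and $W=W(I)$. We use \eqref{E:merge} together with $\theta_j=2\theta_{j+1}$ and \eqref{E:T2}, then \eqref{E:tailW}, and then \eqref{E:cover}:
\begin{align*}
\|Q_r\phi(P_Iy)\|_*&\le2D\,\ell(I)\,\|Q_r\phi(P_Wx)\|_*\\
&\le8D\,\ell(I)\,\|Q_r\phi(P_W\Delta)\|_*+4D\vep\,\ell(I)\\
&\le8D\,\|Q_r\be\Psi_I\|_*+4D\vep\,\ell(I).
\end{align*}
Since $\|Q_r\be\Psi_I\|_*\le\|Q_r\Psi_I\|_*$, combining this with \eqref{E:atoms} yields
\begin{equation}\label{E:large}
\|Q_r\Phi(P_Iy)\|_*\le\frac{C_0}2\|Q_r\Psi_I\|_*+4D\vep\,\ell(I),\qquad\text{where }C_0=16D+8 .
\end{equation}

\medskip\noindent{\bf Step 5. The small scales.}
Put
\[
\eta(I)=\big(\|P_Iy\|^2-C_0\nu(I)\big)^+ ,
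\]
and let $\eta_r$ be the maximum of $\sum\eta(I)$ over all families of disjoint intervals in $\cG_r$. We claim that
\begin{equation}\label{E:rec}
\eta_r\le\frac1{16}\,\eta_{r+2}+(R+1)(4D+1)\vep\qquad(r_0\le r\le r_1-2).
\end{equation}

Let $I\in\cG_r$, and partition it into cells of length $1/n_{r+2}$. By \eqref{E:cell}, Lemma \ref{L:rules}(c) applies to $y$ with $\kappa=b/(\theta_{r+2}n_{r+2})$. For each $j\le r$ it provides at most $n_j$ disjoint intervals $I_{j,i}\in\cG_{r+2}$ inside $I$ with
\begin{align*}
\theta_j\sigma_j(P_Iy)&\le\theta_j\sum_i\big(C_0\nu(I_{j,i})+\eta(I_{j,i})\big)+2\theta_jn_r\kappa\\
&\le C_0(\be\Psi_I)_j+\theta_j\sum_i\eta(I_{j,i})+2\theta_jn_r\kappa ,
\end{align*}
where the second line uses \eqref{E:super}. Apply Lemma \ref{L:dom} with $J=r$, $v=\Phi(P_Iy(s))$ and $w=C_0\Psi_I(s)$, and take the limit in $s$. The last display controls the coordinates $j\le r$, and \eqref{E:large} controls the tail. We obtain
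\[
\|\Phi(P_Iy)\|_*\le C_0\|\Psi_I\|_*+\sum_{j\le r}\theta_j\sum_i\eta(I_{j,i})+n_r\kappa+4D\vep\,\ell(I).
\]
By \eqref{E:nu} and the first assertion of Lemma \ref{L:rules}(c),
\[
\eta(I)\le\sum_{j\le r}\theta_j\sum_i\eta(I_{j,i})+2n_r\kappa+4D\vep\,\ell(I).
\]
Sum this over a disjoint family in $\cG_r$. The family has at most $(R+1)n_r$ members, and its total length is at most $R+1$. For fixed $j$, all the resulting intervals $I_{j,i}$ are disjoint. Finally $2n_r^2\kappa\le\vep$, by \eqref{E:r0} and $n_{r+2}\ge n_r^4$. This proves \eqref{E:rec}.

By \eqref{E:cell}, $\eta_{r_1}\le(R+1)b/\theta_{r_1}=(R+1)4^db/\theta_{r_0}$. Iterating \eqref{E:rec} $d$ times gives
\[
\eta_{r_0}\le(R+1)4^{-d}b/\theta_{r_0}+2(R+1)(4D+1)\vep\le(R+1)(8D+3)\vep=\omega^2 .
\]

\medskip\noindent{\bf Conclusion.}
Taking $I=[0,R+1)$ and using \eqref{E:nu}, we find
\[
\|y-\be y\|^2=\|P_Iy\|^2\le(8C_0+1)\omega^2 .
\]
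Hence $\|x-\be x\|\le(1+\sqrt{8C_0+1})\,\omega$, and the same bound holds for the translate $x^R$, which has the same weak limit. With $C=3+2\sqrt{8C_0+1}$ we get $\|F[u]-F[u(\cdot-R)]\|<C\omega$. The unit vectors $u$ and $u(\cdot-R)$ have disjoint supports, so almost every $s$ produces the required pair.
\end{proof}

\section{Spreading models of spaces that embed into $Z$}\label{S:6}

Theorem \ref{T:CI} will exclude spreading models of finite cotype. To exclude $c_0$ we use the lower estimates of $Z$, through an interlacing argument in the spirit of \cite{Kalton}.

\begin{prop}\label{P:c0}
Assume that $X$ has a spreading model isomorphic to $c_0$. Then every bounded map $\psi\colon B_X\to Z$ satisfies $\rho_\psi(1/16)\le2\omega_\psi(1/R)$ for all $R\in\bn$.
\end{prop}

\begin{proof}
By Section \ref{S:2.2} there is a sequence $(x_i)$ in $X$ with $\frac14\max|a_i|\le\|\sum a_ix_i\|\le4\max|a_i|$ whenever $(a_i)$ has admissible support. For a finitely supported $u\colon\br\to[0,1]$ put
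\[
F[u](s)=\psi\Big(\frac14\sum_tu(t)x_{s(t)}\Big),
\]
with the same convention as in Section \ref{S:5}. For integers $\bar m=(m_1<\dots<m_R)$ let
\[
u_{\bar m}=\frac1R\sum_{i=1}^R\mathbf 1_{\{1,\dots,m_i\}},\qquad F_{\bar m}=F[u_{\bar m}].
\]
Obtain $\tilde u$ from $u_{\bar m}$ by moving its value at $m_1$, which is $1$, to the point $m_1+\frac12$. Then $\|u_{\bar m}-\tilde u\|_\infty=1$. The function $F[\tilde u]$ is an increasing relabeling of $F_{\bar m}$, and the two have the same image under $\be_{m_1-}$. Hence
\begin{equation}\label{E:far}
\rho_\psi(1/16)\le\|F_{\bar m}-F[\tilde u]\|\le2\|P_{[m_1,\infty)}F_{\bar m}\| .
\end{equation}

For $1\le i\le R$ let $\gamma_i$ be the iterated limit along $\cU$ of $\|P_{(c,c']}F_{\bar m}\|$, the integer variables being taken in the order $m_1,\dots,m_{i-1},c,c',m_i,\dots,m_R$. Insert $n_j+1$ variables between $m_{i-1}$ and $m_i$ instead of two. Lemma \ref{L:rules}(b) then gives $n_j\gamma_i^2\le\sup\|\psi\|^2/\theta_j$. Since $\theta_jn_j\to\infty$, we have $\gamma_i=0$.

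Given $\vep>0$, we can therefore find integers
\[
c_1<m_1<d_1<m_1'<c_2<m_2<d_2<m_2'<\dots<c_R<m_R<d_R<m_R'
\]
such that
\[
\sum_{i<R}\|P_{(d_i,c_{i+1}]}F_{\bar m}\|\le\vep,\qquad\sum_{i\le R}\|P_{(c_i,d_i]}F_{\bar m'}\|\le\vep .
\]
Let $I=\bigcup_i(c_i,d_i]$. Since $\|u_{\bar m}-u_{\bar m'}\|_\infty=1/R$, we obtain
\[
\|P_{[m_1,\infty)}F_{\bar m}\|\le\|P_IF_{\bar m}\|+\vep\le\|F_{\bar m}-F_{\bar m'}\|+2\vep\le\omega_\psi(1/R)+2\vep .
\]
Together with \eqref{E:far}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{P:linear}, only (3) remains. Let $\psi$ be a coarse embedding of $X$, or a uniform embedding of $B_X$, into $Z$.

Suppose first that $X$ has a spreading model isomorphic to $c_0$. In the uniform case, Proposition \ref{P:c0} is contradictory for large $R$. In the coarse case we apply it to $\psi(R\,\cdot)$ and get $\rho_\psi(R/16)\le2\omega_\psi(1)$ for all $R$, which is also impossible.

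Suppose now that some spreading model $E$ of $X$ does not contain the spaces $\ell_\infty^n$ uniformly. Passing to differences, we may assume that its fundamental sequence is an unconditional basis. Take $(x_i)$ as in \eqref{E:sm} and $\Theta$ as in Theorem \ref{T:OS}, extended homogeneously to $B_{\ell_2}$. Define
\[
j\colon\mathcal B\to B_X,\qquad j(u)=\frac12\sum_i\Theta(u)_i\,x_i .
\]
For admissible pairs we have $\|j(u)-j(v)\|\le\omega_\Theta(\|u-v\|_2)$. There is also $c>0$ such that $\|j(u)-j(v)\|\ge c$ for all admissible pairs of disjointly supported unit vectors.

In the coarse case, given $\lambda>0$, choose $\delta$ with $\lambda\omega_\Theta(\delta)\le1$. Theorem \ref{T:CI} applied to $u\mapsto\psi(\lambda j(u))$ gives $\rho_\psi(\lambda c)\le C(\omega_\psi(1)+1)$. This fails for large $\lambda$. In the uniform case, Theorem \ref{T:CI} applied to $\psi\circ j$ gives $0<\rho_\psi(c)\le C\omega_\psi(\omega_\Theta(\delta))$ for every $\delta>0$. This fails for small $\delta$.
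\end{proof}

\section{Hilbert space as a quotient of a subspace}\label{S:7}

In this section $X\oplus X^*$ carries the norm and the symmetric bilinear form
\[
\|(x,x^*)\|^2=\tfrac12\big(\|x\|^2+\|x^*\|^2\big),\qquad
\big[(x,x^*),(y,y^*)\big]=\tfrac12\big(x^*(y)+y^*(x)\big).
\]
Thus $|[p,p']|\le\|p\|\,\|p'\|$. The set $\cM(X)=\{p:[p,p]=\|p\|^2\}$ is the graph of the duality map of $X$. We shall copy a dense subset of $\ell_2$ into $\cM(X)$, one point at a time, in such a way that inner products are preserved. The link between extension problems and monotone operators goes back to Minty \cite{Minty}.

If $\dim E=m$, the form on $E\oplus E^*$ has signature $(m,m)$. Hence every subspace on which it is non-negative lies in an $m$-dimensional one. The orthogonal complement of the latter is an $m$-dimensional subspace on which the form is non-positive.

\begin{lem}\label{L:minty}
Let $\dim E=m$, and let $N\subset E\oplus E^*$ be an $m$-dimensional subspace on which the form is non-positive. Then every translate of $N$ meets $\cM(E)$.
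\end{lem}

\begin{proof}
The set $\{(x,-x^*):(x,x^*)\in v+N\}$ is the graph of a monotone operator $A$. It is maximal monotone because $N$ is a maximal non-positive subspace. Rockafellar's theorem states that $A+J$ is onto when $A$ is maximal monotone on a reflexive space with duality map $J$ (see \cite{Rockafellar}, and \cite{SZ} for arbitrary norms). A solution of $0\in Ax+Jx$ gives the required point.
\end{proof}

\begin{prop}\label{P:ext}
Let $X$ be infinite dimensional, let $h_1,\dots,h_n,h\in\ell_2$, and let $p_1,\dots,p_n\in X\oplus X^*$ satisfy $[p_i,p_j]=\langle h_i,h_j\rangle$. Then there is $p\in\cM(X)$ with $\|p\|=\|h\|_2$ and $[p,p_i]=\langle h,h_i\rangle$ for all $i$.
\end{prop}

\begin{proof}
Choose a subspace $E\subset X$ of dimension $m>n$ that contains the first components of the $p_i$, and restrict their second components to $E$. By the Hahn--Banach theorem it suffices to find $p$ in $\cM(E)$. So we work in $E\oplus E^*$.

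The form is non-negative on $V_0=\operatorname{span}\{p_i\}$. Let $\sum c_ih_i$ be the orthogonal projection of $h$ onto $\operatorname{span}\{h_i\}$, and put $w=\sum c_ip_i$. Then $[w,p_i]=\langle h,h_i\rangle$ and $[w,w]\le\|h\|_2^2$. The orthogonal complement of $V_0$ has codimension less than $m$, so it contains a vector $e$ with $[e,e]=1$. The form is non-negative on $V_0+\br e$. Hence there is an $m$-dimensional subspace $N$, orthogonal to $V_0+\br e$, on which the form is non-positive.

For $\tau\ge0$ let
\[
K_\tau=\cM(E)\cap(w+\tau e+N).
\]
This set is non-empty by Lemma \ref{L:minty}. It is convex, being the zero set of the function $\|p\|^2-[p,p]$, which is non-negative and convex on $w+\tau e+N$. Every $p\in K_\tau$ satisfies
\[
[p,p_i]=\langle h,h_i\rangle,\qquad\|p\|^2=[p,p]\le\|h\|_2^2+\tau^2,\qquad\tau=[p,e]\le\|p\|\,\|e\| .
\]
Consider the set of $\tau$ for which $K_\tau$ contains a point of norm at most $\|h\|_2$, and the set of $\tau$ for which it contains a point of norm at least $\|h\|_2$. The first contains $0$ and the second contains all large $\tau$. Both are closed by compactness, and they cover $[0,\infty)$. So they have a common point $\tau$, and the convex set $K_\tau$ contains a point of norm $\|h\|_2$.
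\end{proof}

\begin{proof}[Proof of Theorem E]
Let $(h_i)$ be dense in $B_{\ell_2}$. By Proposition \ref{P:ext} we can choose recursively $p_i\in\cM(X)$ with $[p_i,p_j]=\langle h_i,h_j\rangle$ for all $i,j$. Let $V$ be their closed linear span. For finite sums,
\[
\Big\|\sum c_ih_i\Big\|_2^2=\Big[\sum c_ip_i,\sum c_ip_i\Big]\le\Big\|\sum c_ip_i\Big\|^2 .
\]
So $p_i\mapsto h_i$ extends to an operator $V\to\ell_2$ of norm at most one. Since $\|p_i\|=\|h_i\|_2$, it maps $B_V$ onto a dense subset of $B_{\ell_2}$. It therefore induces an isometry from a quotient of $V$ onto $\ell_2$.
\end{proof}

\section{Final comments and open problems}

The obstruction in Theorem D is of a new kind. By \cite{BLS}, every infinite dimensional subspace of $Z$ equi-coarsely contains the Hamming graphs. Since such a subspace contains the spaces $\ell_\infty^n$ uniformly, it also contains a bi-Lipschitz copy of every locally finite metric space \cite{BL08}.

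The map $j$ of Section \ref{S:6} shows that Theorem \ref{T:CI} fails for every target that has a spreading model of finite cotype. Our method thus cannot decide the following question, which we leave open.

\begin{pb}
Does $\ell_2$ coarsely embed into every infinite dimensional Banach space of finite cotype?
\end{pb}

Theorem A(1) is optimal for estimates that hold on all block sequences. It says nothing about spaces in which $n$ successive blocks are uniformly Hilbertian as soon as they are supported beyond $n$.

\begin{pb}
Does $\ell_2$ coarsely embed into every asymptotic-$\ell_2$ space?
\end{pb}

\begin{thebibliography}{99}

\bibitem{BL08} F.~Baudier and G.~Lancien, \emph{Embeddings of locally finite metric spaces into Banach spaces}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1029--1033.

\bibitem{Book} F.~Baudier and G.~Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

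\bibitem{BLMS1} F.~Baudier, G.~Lancien, P.~Motakis and Th.~Schlumprecht, \emph{A new coarsely rigid class of Banach spaces}, J. Inst. Math. Jussieu \textbf{20} (2021); arXiv:1806.00702.

\bibitem{BLMS2} F.~Baudier, G.~Lancien, P.~Motakis and Th.~Schlumprecht, \emph{The geometry of Hamming-type metrics and their embeddings into Banach spaces}, Israel J. Math. \textbf{244} (2021); arXiv:2004.04805.

\bibitem{BLS} F.~Baudier, G.~Lancien and Th.~Schlumprecht, \emph{The coarse geometry of Tsirelson's space and applications}, J. Amer. Math. Soc. \textbf{31} (2018), 699--717.

\bibitem{BeL} B.~Beauzamy and J.-T.~Laprest\'e, \emph{Mod\`eles \'etal\'es des espaces de Banach}, Hermann, Paris, 1984.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol.~1}, Amer. Math. Soc., 2000.

\bibitem{CJT} P.~G.~Casazza, W.~B.~Johnson and L.~Tzafriri, \emph{On Tsirelson's space}, Israel J. Math. \textbf{47} (1984), 81--98.

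\bibitem{CS} P.~G.~Casazza and T.~J.~Shura, \emph{Tsirelson's space}, Lecture Notes in Math. 1363, Springer, 1989.

\bibitem{Kalton} N.~J.~Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. \textbf{58} (2007), 393--414.

\bibitem{Krivine} J.-L.~Krivine, \emph{Sous-espaces de dimension finie des espaces de Banach r\'eticul\'es}, Ann. of Math. \textbf{104} (1976), 1--29.

\bibitem{KL} D.~Kutzarova and P.-K.~Lin, \emph{Remarks about Schlumprecht space}, Proc. Amer. Math. Soc. \textbf{128} (2000), 2059--2068.

\bibitem{LP} J.-L.~Lions and J.~Peetre, \emph{Sur une classe d'espaces d'interpolation}, Publ. Math. IH\'ES \textbf{19} (1964), 5--68.

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Metric cotype}, Ann. of Math. \textbf{168} (2008), 247--298.

\bibitem{Milman} V.~D.~Milman, \emph{Almost Euclidean quotient spaces of subspaces of a finite-dimensional normed space}, Proc. Amer. Math. Soc. \textbf{94} (1985), 445--449.

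\bibitem{Minty} G.~J.~Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. \textbf{29} (1962), 341--346.

\bibitem{Nowak} P.~W.~Nowak, \emph{On coarse embeddability into $\ell_p$-spaces and a conjecture of Dranishnikov}, Fund. Math. \textbf{189} (2006), 111--116.

\bibitem{OS1} E.~Odell and Th.~Schlumprecht, \emph{The distortion problem}, Acta Math. \textbf{173} (1994), 259--281.

\bibitem{OS2} E.~Odell and Th.~Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Oper. Theory Adv. Appl. \textbf{77} (1995), 177--198.

\bibitem{Ostrovskii} M.~I.~Ostrovskii, \emph{Coarse embeddability into Banach spaces}, Topology Proc. \textbf{33} (2009), 163--183.

\bibitem{Rockafellar} R.~T.~Rockafellar, \emph{On the maximality of sums of nonlinear monotone operators}, Trans. Amer. Math. Soc. \textbf{149} (1970), 75--88.

\bibitem{Schlumprecht} Th.~Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. \textbf{76} (1991), 81--95.

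\bibitem{SZ} S.~Simons and C.~Z\u{a}linescu, \emph{Fenchel duality, Fitzpatrick functions and maximal monotonicity}, J. Nonlinear Convex Anal. \textbf{6} (2005), 1--22.

\bibitem{Tsirelson} B.~S.~Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. \textbf{8} (1974), 138--141.

\end{thebibliography}

\end{document}
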